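# Bernoulli measures up to homeomorphism, and self-similar Cantor sets up to Lipschitz equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify Bernoulli measures on Cantor space up to homeomorphism, for all finite alphabets and all weights. For algebraic weights the classification is decidable. We also determine which Bernoulli measures are good in Akin's sense. We then apply the classification to the Falconer–Marsh problem. We obtain a decidable algebraic criterion for bi-Lipschitz equivalence of two dust-like self-similar sets, provided one of them is *tame*, and show that the criterion fails without this hypothesis.

## 1. Introduction

### 1.1 Bernoulli measures

Let $p=(p_1,\dots,p_n)$, $n\ge2$, be a probability vector with positive entries. Let $X_p$ be $\{1,\dots,n\}^{\mathbb N}$ with the product measure $\mu_p$. The cylinder $[w]$ has measure $p^w=\prod_k p_{w_k}$. When does a homeomorphism carry $\mu_p$ to $\mu_q$?

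For two symbols this is a question of Oxtoby. Yingst [Y] answered it, after work of Navarro-Bermúdez [NB], Austin [Au], Dougherty–Mauldin–Yingst [DMY] and others. I know of no earlier classification for larger alphabets, even with rational weights.

The main general tool has been Akin's theorem [Ak] that good measures are classified by their values on clopen sets. A measure is *good* if, for clopen $U,V$ with $\mu(U)<\mu(V)$, some clopen subset of $V$ has measure $\mu(U)$. The good Bernoulli measures were determined in [ADMY] for two symbols and for rational weights. Bezuglyi and Handelman [BH] translated goodness to dimension groups. Handelman [H] characterized it for the dimension groups of lattice random walks, under an approximate divisibility hypothesis.

Write $\langle p\rangle\subset\mathbb N[p]\subset\mathbb Z[p]\subset\mathbb R$ for the multiplicative monoid, semiring and ring generated by the weights. Put $J_i=\sum_{k\ne i}p_k\mathbb Z[p]$, so that $p_i\equiv1 \pmod{J_i}$.

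For a multiplicative monoid $\Lambda\subset(0,\infty)$ and $a\in\Lambda$, put
$$F(a)=\{b\in\Lambda: a^N/b\in\Lambda\text{ for some }N\ge1\},\qquad G(a)=a^{\mathbb Z}F(a).$$
Then $G(a)$ is a group and $G(a)\cap\Lambda=F(a)$. A product of elements of $\Lambda$ lies in $F(a)$ exactly when every factor does.

Call $\Lambda$ **$p$-admissible** if

- (A0) $\langle p\rangle\subset\Lambda\subset\mathbb N[p]$;
- (A1) $\Lambda\subset G(p_i)\langle p\rangle$ for every $i$;
- (A2) $F(p_i)\subset1+J_i$ for every $i$.

Put $\nu_p(a)=\min(2,\#\{k:p_k\in F(a)\})$. Call $i$ *rigid* if $\nu_p(p_i)=1$. If $i$ is not rigid, then $J_i$ contains a power of $p_i$, hence contains $1$, and (A2) is automatic.

**Theorem 1.** *For probability vectors $p,q$ of any lengths, the following are equivalent.*

*(a) $\mu_p$ and $\mu_q$ are homeomorphic.*

*(b) Some homeomorphism between nonempty clopen subsets of $X_p$ and $X_q$ multiplies measure by a constant.*

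*(c) Some monoid $\Lambda$ is both $p$-admissible and $q$-admissible, and $\nu_p=\nu_q$ at every $p_i$ and every $q_j$.*

*In (c), $\Lambda$ can be taken finitely generated and inside the group generated by the weights. There is a largest $p$-admissible monoid $L_p$, and $(L_p,\nu_p)$ is a complete invariant of $\mu_p$.*

For example, suppose $1/p_1\in\mathbb N[p]$. The definition gives
$$L_p=\{u: u^{\pm1}\in\mathbb N[p],\ u\in1+J_1\}\cdot\langle p\rangle .$$
The vectors $(\frac14,\frac34)$ and $(\frac14,\frac38,\frac38)$ have monoids $4^{\mathbb Z}3^{\mathbb N}$ and $4^{\mathbb Z}6^{\mathbb N}$, so their measures are not homeomorphic. The vectors $(\frac18,\frac18,\frac34)$ and $(\frac12,\frac18,\frac38)$ both have monoid $2^{\mathbb Z}3^{\mathbb N}$ and $\nu\equiv2$, so theirs are. None of these four measures is good.

Let $\Delta\subset\mathbb R^n$ be the closed simplex of probability vectors, with vertices $e_i$.

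**Theorem 2.** *(i) $\mu_p$ is good if and only if every $p_i$ is a unit of $\mathbb Z[p]$ and $p$ is the only common zero in $\Delta$ of the integer polynomials vanishing at $p$.*

*(ii) There is an algorithm deciding whether two Bernoulli measures with algebraic weights are homeomorphic.*

Part (i) answers the title question of [ADMY] for all alphabets.

### 1.2 Self-similar sets

Let $r=(r_1,\dots,r_n)$, $n\ge2$, be a list in $(0,1)$. Let $K_r$ be $\{1,\dots,n\}^{\mathbb N}$, where two points with longest common prefix $w$ are at distance $r^w$. We call $r^w$ the *weight* of $[w]$. Every self-similar set with ratios $r$ and disjoint pieces (a *dust-like* set) is bi-Lipschitz equivalent to $K_r$.

Falconer and Marsh [FM] asked when $K_r$ and $K_t$ are bi-Lipschitz equivalent, and found necessary conditions. The main known classifications are the following.

- Rao, Ruan and Wang [RRW1] treated two lists of length two, and multiplicatively independent lists of equal length.
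- Rao and Zhang [RZ] treated two *coplanar* lists. A list is coplanar if some homomorphism from the group it generates to $\mathbb Z$ sends every ratio to $1$.
- Xi and Xiong [XX] treated *commensurable* lists, whose ratios are powers of a single number.

There is also a general criterion through graph-directed structures, which does not give a decision procedure; see [RRW2, §3].

Let $\Gamma_r$ be the group generated by the $r_i$, and let $C_r=\{\prod r_i^{a_i}:a_i\in\mathbb Q_{\ge0}\}$. The group $\Omega$ generated by $C_r$ is a rational vector space, written multiplicatively, in which $C_r$ is a pointed polyhedral cone. A *character* is a homomorphism $\chi:\Omega\to(0,\infty)$. Put
$$H_r=\Big\{\chi:\sum_i\chi(r_i)=1\Big\}.$$

For a monoid $\Lambda\subset\Omega$, let $\mathbb Z\Lambda$ be the ring of *formal* sums of its elements. Such sums define functions on $H_r$. Let $P=\sum r_i$ and $Q=\sum t_j$, as formal sums.

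In the Laurent polynomial ring $\mathbb Z\Gamma_r$, write $1-P=fg$, where $f$ is the irreducible factor vanishing on $H_r$. Both factors can be taken with constant term $1$ and support in $C_r$ (§4.1). Call $r$ **tame** if $g(z)\ne0$ for every monoid homomorphism $z:C_r\cap\Gamma_r\to(\mathbb C,\times)$ with $(z(r_i))_i\in\Delta$.

The list $r$ is tame in each of these cases (§4.1).

- (T1) $1-P$ is irreducible. This includes all coplanar lists, and so all multiplicatively independent ones.
- (T2) For each face of $C_r$, the ratios on that face generate the intersection of its span with $\Gamma_r$. This includes all commensurable lists.

**Theorem 3.** *Consider the following statements.*

*(a) $K_r$ and $K_t$ are bi-Lipschitz equivalent.*

*(b) $C_r=C_t$, $H_r=H_t$, and $\mu_{\chi(r)}$ is homeomorphic to $\mu_{\chi(t)}$ for every $\chi\in H_r$.*

*(c) $C_r=C_t$, $H_r=H_t$, and some finitely generated monoid $\Lambda\subset C_r$ containing all $r_i$ and $t_j$ satisfies:*

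- *(c1) for each extreme ray $\rho$ of $C_r$, we have $\Lambda\subset G_\rho\langle r\rangle\cap G_\rho\langle t\rangle$, where $G_\rho$ is the cyclic group generated by $\Lambda\cap\rho$;*
- *(c2) $\mathbb Z\langle r\rangle$, $\mathbb Z\langle t\rangle$ and $\mathbb Z\Lambda$ define the same ring of functions on $H_r$.*

*Always (a) ⇒ (b) ⇔ (c), and (c) is decidable from the multiplicative relations among the ratios. If $r$ is tame, then all three statements are equivalent, for every $t$. Without tameness, (c) does not imply (a).*

Every list in the three classifications above is tame, and Theorem 3 places no restriction on the second list. It does not settle the Falconer–Marsh problem when neither list is tame.

**Corollary 4.** *Let $r_1,\dots,r_n$ be multiplicatively independent. Then $K_t$ is bi-Lipschitz equivalent to $K_r$ if and only if $t_j=m_j(r)$ for monomials $m_j\in\mathbb Z[x_1,\dots,x_n]$ that sum to $1$ in the ring $\mathbb Z[x]/(1-\sum x_i)$ and generate that ring.*

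For example, the list $(x^4,x^3y,xy,xy,xy,y^3)$ is equivalent to $(x,y)$. Indeed, modulo $x+y=1$ it sums to $1$ and generates successively $x^3$, $x^2=(xy)^2+2x^3-x^4$, and $x=xy+x^2$. It is not the list of weights of a partition into cylinders, since only two words have weight $xy$. So the criterion conjectured for this case in [RRW2, §3] is too restrictive. I make no priority claim for the case $n=2$; compare [XX].

The back-and-forth scheme of §2 follows [DMY]. The use of multiplicative traces to prove positivity comes from Handelman's work; see [H].

## 2. Proof of Theorem 1

We use two classical facts. Write $x=(x_1,\dots,x_n)$.

**Pólya's theorem** [HLP, §2.24]. If a polynomial is strictly positive on $\Delta$, then for all large $N$ the homogeneous polynomial of degree $N$ agreeing with it on $\Delta$ has nonnegative coefficients.

**Integer approximation.** A continuous function on $\Delta$ with integer values at the vertices is a uniform limit of polynomials in $\mathbb Z[x]$. To see this, round the coefficients of its $N$th Bernstein polynomial. Only monomials with multinomial coefficient at least $N$ are affected, so the error is at most $1/N$.

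### 2.1 The splitting lemma

Fix a $p$-admissible $\Lambda$. A **die** is a finite list in $\Lambda$ with sum $1$ that has, for each $i$, at least one term in $F(p_i)$, and exactly one if $i$ is rigid.

The list $p$ is a die. Replacing each term $\lambda$ of a die by $\lambda$ times a die gives a die. If $V\in\mathbb N[x]$ equals $1$ at $p$ and at every vertex, then its monomials, evaluated at $p$, form a die. Monomials are always listed with multiplicity.

**Lemma 5.** *(i) For each $\lambda\in\Lambda$ there is a die $d$ such that all terms of $\lambda d$ lie in $\langle p\rangle$.*

*(ii) For each die $(\lambda_k)$ there is a partition $X_p=\bigsqcup U_k$ in which $U_k$ is a finite disjoint union of cylinders whose measures form $\lambda_k$ times a die.*

*Proof.* **Step 1.** *For $u\in G(p_i)$ and all large $N$, there is $W\in\mathbb N[x]$ with $W(p)=up_i^N$ and $W(e_j)=\delta_{ij}$.*

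We may assume $u\in F(p_i)$, say $uu'=p_i^c$ with $u'\in\Lambda$ and $c\ge1$. By (A2), $u-1=\sum_{k\ne i}p_kh_k$ with $h_k\in\mathbb Z[p]$. For $l\ge1$,
$$u=p_i^{l+c}+u\sum_{k\ne i}p_k\big(1+p_i+\dots+p_i^{l+c-1}+u'h_kp_i^l\big).$$
Write $u'h_k=B_k(p)$ with $B_k\in\mathbb Z[x]$. If $l\ge\max_\Delta|B_k|$, then $1+x_i+\dots+x_i^{l+c-1}+B_kx_i^l\ge1$ on $\Delta$. By Pólya's theorem each bracket lies in $\mathbb N[p]$, and so does $u$.

Hence $u=W_0(p)$ with $W_0\in x_i^{l+c}+\sum_{k\ne i}x_k\mathbb N[x]$. Take $W=x_i^NW_0$.

**Step 2.** Let $\lambda\in\Lambda$. By (A1) there are monomials $m_i$ with $u_i=m_i(p)/\lambda\in F(p_i)$. Fix any such choice.

For large $N$, write $(\sum x_i)^{nN}=\sum x_i^NE_i$ with $E_i\in\mathbb N[x]$. Then $E_i(e_i)=1$. Apply Step 1 to $1/u_i$ and multiply by $E_i$. This gives $W_i\in\mathbb N[x]$ with
$$W_i(e_j)=\delta_{ij},\qquad\sum_i u_iW_i(p)=1 .$$
Put $S_\lambda=\sum m_iW_i$. Its monomials, evaluated at $p$ and divided by $\lambda$, form a die. Indeed, exactly one monomial of $\sum_i W_i$ is a power of $x_j$. It gives a term in $F(p_j)$, and no other monomial does if $j$ is rigid. This proves (i). Note that $S_\lambda(e_i)=m_i(e_i)$.

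**Step 3.** Given a die $(\lambda_k)$, choose $k(i)$ with $\lambda_{k(i)}\in F(p_i)$. In Step 2 for $\lambda_k$, we can arrange that $m_i$ is a power of $x_i$ exactly when $k=k(i)$.

For $k=k(i)$ this is clear. If $k\ne k(i)$ and $m_i$ is a power of $x_i$, then $\lambda_k\in F(p_i)$, so $i$ is not rigid. In that case multiply $m_i$ by some $x_j$ with $j\ne i$ and $p_j\in F(p_i)$.

Now $S=\sum_kS_{\lambda_k}$ equals $1$ at $p$ and at every vertex.

**Step 4.** Write $S=\sum_\alpha M_\alpha$ as a sum of monomials. These include a power of each variable. So $S>0$ on $\Delta$, and $\sum M_\alpha E_\alpha=1$ on $\Delta$ for some $E_\alpha\in\mathbb Z[x]$. Choose $W\in\mathbb Z[x]$ uniformly close to $1/S$, and put
$$V=1+(1-S)W,\qquad V_\alpha=V+E_\alpha(1-SV).$$
Then $\sum M_\alpha V_\alpha=1$ on $\Delta$. Each $V_\alpha$ equals $1$ at $p$ and at the vertices. It is also close to $1/S$, hence positive.

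By Pólya's theorem we may take $V_\alpha\in\mathbb N[x]$, homogeneous of degree $N-\deg M_\alpha$. Then $\sum M_\alpha V_\alpha=(\sum x_i)^N$. Distribute the words of length $N$ according to this identity. Let $U_k$ be the union of the cylinders assigned to the monomials $M_\alpha$ of $S_{\lambda_k}$. Each $V_\alpha$ gives a die, so (ii) follows. ∎

### 2.2 Sufficiency

Assume (c). We first check that $p$ and $q$ have the same dice. Each $F(q_j)$ contains some $p_i$, and hence contains $F(p_i)$. If $j$ is rigid, then so is $i$. Moreover $F(p_i)$ contains a weight of $q$, necessarily $q_j$, so $F(p_i)=F(q_j)$. Thus every $p$-die is a $q$-die, and the converse is symmetric.

Consider pairs of sets, one on each side, in which one set is a cylinder of measure $a$ and the other is a disjoint union of cylinders whose measures form $a$ times a die. Subdivide each cylinder of the union once, and apply Lemma 5(ii) inside the single cylinder. This partitions the pair into pairs of the same kind, with the sides reversed.

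Start from $(X_p,X_q)$ and iterate. We obtain matching nested clopen partitions, with equal measures and mesh tending to zero. They define a measure-preserving homeomorphism, which proves (a).

We may also take $q=p$ and start from any die $(\lambda_k)$. This gives a measure-preserving homeomorphism
$$X_p\cong\bigsqcup_k\lambda_kX_p,\tag{1}$$
where $\lambda X_p$ carries the measure $\lambda\mu_p$.

### 2.3 Necessity

An *$a$-map* is a homeomorphism between clopen sets that multiplies measure by $a$. Define $L_p$ to be the set of $a>0$ such that $X_p$ is covered by domains of $a$-maps into $X_p$. It is a monoid containing the weights.

**$L_p$ is admissible.** Let $a\in L_p$. Partitioning $X_p$ into finitely many such domains shows $a\in\mathbb N[p]$.

Take an $a$-map $\phi$ defined near $i^\infty=iii\dots$. Choose $k$, $v$, $k'$ with $\phi[i^k]\supset[v]\supset\phi[i^{k'}]$. Rescaling cylinders shows that $p^v/(ap_i^k)$ and $ap_i^{k'}/p^v$ lie in $L_p$. Their product is a power of $p_i$, so both lie in $F(p_i)$. This gives (A1).

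Suppose also that $a\in F(p_i)$ and $i$ is rigid. Then $p^v\in F(p_i)$ for arbitrarily long prefixes $v$ of $\phi(i^\infty)$. So $\phi$ fixes $i^\infty$. Every clopen set containing $i^\infty$ has measure in $1+J_i$. Hence $ap_i^k\in1+J_i$, which gives (A2).

**$L_p$ is the largest admissible monoid.** Let $\lambda$ lie in an admissible monoid, and apply (1) to the die of Lemma 5(i). Each piece is carried onto a cylinder by a $\lambda$-map. So $\lambda\in L_p$.

**Finite generation.** If $ap_i^N\in L_p$ for all $i$, then $ap^w\in L_p$ for all words of length $nN$, and so $a\in L_p$. Therefore $L_p=\bigcap_iG(p_i)\langle p\rangle$. For any finitely generated group $\Gamma$ containing the weights, it follows that
$$L_p\cap\Gamma=\bigcap_i\,(G(p_i)\cap\Gamma)\langle p\rangle.\tag{2}$$
This monoid is finitely generated by Gordan's lemma. Intersecting with $\Gamma$ replaces $F(a)$ and $G(a)$ by their intersections with $\Gamma$. It therefore preserves admissibility and $\nu_p$.

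**(b) implies (c).** Restricting to cylinders gives a $c$-map $\phi$ of all of $X_p$ into $X_q$, and a $c'$-map $\psi$ of all of $X_q$ into $X_p$. If $a\in L_p$, then every clopen $U\subset X_p$, being a finite union of cylinders, is covered by domains of $a$-maps into $U$. Taking $U=\psi(X_q)$ gives $L_p\subset L_q$. By symmetry, $L_p=L_q=:L$.

Suppose $\phi(X_p)\supset[v]\supset[vv']\supset\phi[w]$. We obtain maps $X_p\to X_q\to X_p$ with factors $cp^w/q^{vv'}$ and $q^v/c$. Hence
$$p^w/q^{v'}\in L.\tag{3}$$

Fix $a\in L$. Let $Z_p\subset X_p$ consist of the sequences all of whose letters have weights in $F(a)$, and define $Z_q$ likewise. According as $\nu_p(a)$ is $0$, $1$ or $2$, the set $Z_p$ is empty, a point, or a Cantor set.

Given $\xi\in Z_p$, choose $v$ with $\phi(\xi)\in[v]\subset\phi(X_p)$. By (3), $\phi$ maps a neighbourhood of $\xi$ in $Z_p$ into $vZ_q$. Thus $\nu_p(a)\le\nu_q(a)$, and symmetry gives equality.

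Since (a) trivially implies (b), Theorem 1 is proved. ∎

## 3. Proof of Theorem 2

Let $Z\subset\Delta$ be the common zero set of the integer polynomials vanishing at $p$. Then
$$W\in\mathbb Z[x],\quad W>0\text{ on }Z\quad\Longrightarrow\quad W(p)\in\mathbb N[p].\tag{4}$$
Indeed, add to $W$ a large multiple of the sum of the squares of generators of that ideal, and apply Pólya's theorem.

### 3.1 Good measures

Assume the two conditions in (i). By (4), every positive element of $\mathbb Z[p]$ lies in $\mathbb N[p]$. So the group generated by the weights is admissible, and every list in it with sum $1$ is a die.

Let $a\in\mathbb Z[p]\cap(0,1)$. Write $a$ and $1-a$ as sums of monomials. Lemma 5(ii) then gives a clopen set of measure $a$. Since $p^w$ is a unit, $[w]$ contains clopen sets of every measure in $\mathbb Z[p]\cap[0,p^w]$. Filling a clopen set one cylinder at a time proves goodness.

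Conversely, let $\mu_p$ be good. For long $w$, the cylinder $[i]$ contains a clopen set of measure $p^w$, so $p^w\in p_i\mathbb N[p]$. Summing over the words of one length gives $1/p_i\in\mathbb N[p]$.

Let $b>c$ lie in $\mathbb N[p]$, and choose $N$ with $p_1^Nb<1$. By goodness, applied one monomial at a time, $p_1^Nb$ and $p_1^Nc$ are measures of clopen sets. So is their difference, and hence $b-c\in\mathbb N[p]$. Every ring homomorphism $\mathbb Z[p]\to\mathbb R$ sending $p$ into $\Delta$ therefore preserves order, and so is the inclusion. Thus $Z=\{p\}$. ∎

### 3.2 The algorithm

Let $\Gamma$ be the group generated by the weights of $p$ and $q$. A basis of $\Gamma$ is computable. It suffices to compute the groups $G_i=G(p_i)\cap\Gamma$ in (2), and those for $q$. Equality of the two monoids (2) and the condition on $\nu$ are then statements of Presburger arithmetic, which is decidable.

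Let $U_i$ be the group of $u\in\Gamma$ that are units of $\mathbb Z[p][1/p_i]$, are congruent to $1$ modulo the ideal generated by $J_i$, and are positive under each real embedding of $\mathbb Q(p)$ that keeps all $p_k$ positive. The ring $\mathbb Z[p][1/p_i]$ has finite index in a ring of $S$-integers. So $U_i$ is computable from valuations, signs and congruences.

Call a family of subgroups $G_i'\subset U_i$ *coherent* if $p_i\in G_i'$ and $G_i'\subset p_i^{\mathbb Z}G_j'\langle p\rangle$ for all $i,j$. Coherence is decidable, and $(G_i)$ is coherent.

For any coherent family, $\Lambda'=\bigcap_jG_j'\langle p\rangle$ is admissible:

- (A0) follows from $\bigcap_j\mathbb Z[p][1/p_j]=\mathbb Z[p]$ and (4).
- Coherence puts $G_i'$ inside the group $G(p_i)$ of $\Lambda'$. This gives (A1).
- If $i$ is rigid and $up^w\in F(p_i)$ with $u\in G_i'$, then $w$ uses only the letter $i$. This gives (A2).

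So $(G_i)$ is the largest coherent family.

The unit group of the monoid $p_i^{\mathbb Z}G_j\langle p\rangle$ is $G_j\Pi_{ij}$, where $\Pi_{ij}$ is generated by those $p_k$ that are units in it. Hence $(G_i)$ solves
$$G_i'\subset U_i,\qquad G_i'\subset G_j'\Pi_{ij}\quad\text{for all }i,j.\tag{5}$$
Any larger solution is coherent, so $(G_i)$ is the largest solution. There are finitely many possibilities for $(\Pi_{ij})$. We compute the largest solution of (5) for each, and keep the largest coherent one.

To solve (5), start from $(U_i)$ and repeatedly replace $G_i'$ by $G_i'\cap\bigcap_jG_j'\Pi_{ij}$. If the largest solution has finite index in $(U_i)$, this stops at that solution.

Otherwise, for some prime $\ell$, the largest solution in $\mathbb Z_\ell$-submodules of the $U_i\otimes\mathbb Z_\ell$ does not have full rank. For if all had full rank, $(U_i\otimes\mathbb Z_\ell)$ would be a solution for almost all $\ell$, and the local solutions would glue to a solution of finite index.

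That $\ell$-adic solution is first-order definable in $\mathbb Q_\ell$, because submodules have boundedly many generators. The theory of $\mathbb Q_\ell$ is decidable, and its algebraic elements form an elementary subfield [AK]. So a search, run in parallel, finds $\ell$, $i$, an algebraic $\alpha\in\mathbb Q_\ell$ of some degree $e$, and integer linear forms $\omega_0,\dots,\omega_{e-1}$ on $U_i$, not all zero, such that $\sum\alpha^k\omega_k$ kills the $i$th component.

Every $\omega_k$ then kills the $i$th component of any solution of (5). Replace $U_i$ by their common kernel and restart. The rank drops at each restart, so the procedure terminates. ∎

## 4. Lipschitz invariants

### 4.1 Preliminaries

Write $C=C_r$ and $H=H_r$. Let $\bar H$ be the set of monoid homomorphisms $z:C\to[0,\infty)$ with $P(z)=1$. The map $z\mapsto(z(r_i))$ identifies it with a closed subset of $\Delta$. Put $z_s(\lambda)=z(\lambda)\lambda^s$.

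For a character $\chi$, the function $s\mapsto P(\chi_s)$ decreases from $\infty$ to $0$ with nonzero derivative. So each line $\{\chi_s\}$ meets $H$ once, and $H$ is a connected analytic hypersurface.

The set $H$ is dense in $\bar H$. Indeed, $z\in\bar H$ is supported on a face of $C$. Choose a character $\chi$ agreeing with $z$ there, and a linear form $\ell\ge0$ on $C$ vanishing exactly there. Then $\chi e^{-T\ell}\to z$ as $T\to\infty$, and the parameter $s$ needed to move this character into $H$ tends to $0$.

The elements of $\mathbb Z\Gamma_r$ vanishing on $H$ form a prime ideal of height one. It is generated by an irreducible factor $f$ of $1-P=fg$. Normalize $f$ and $g$ so that their largest monomial is $1$, with coefficient $1$. Newton polytopes add under multiplication, so both are supported in $C$.

We can now check (T1) and (T2). In (T1), $g=1$. For a coplanar list, $1-P=1-r_1(P/r_1)$ is linear in the variable $r_1$, and so is irreducible. In (T2), any $z$ as in the definition of tameness is nonnegative, so it lies in $\bar H$ and $f(z)=0$. The zero of $s\mapsto1-P(z_s)$ is simple, so $g(z)\ne0$.

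Call $\chi\in H$ *generic* if every element of $\mathbb Z\Omega$ that vanishes at $\chi$ vanishes on $H$. Generic points exist, by analyticity and countability. They are injective on $\Omega$. Otherwise $H$ would lie in, and hence equal, a hyperplane $\{\chi(\gamma)=1\}$ with $\gamma\neq1$. But $H$ does not contain the trivial character.

Let $\Lambda\subset C$ be a finitely generated monoid containing the $r_i$, and put $A=\mathbb Z\Lambda$. Each element of $\Lambda$ has a power in $\langle r\rangle$, so $\Lambda$ is a finite union of translates of $\langle r\rangle$. Inequalities and absolute values in $A$ are coefficientwise. We write $a/(1-P)$ for the series $a\sum_k P^k$.

Write $a\to b$ if $b=a+(P-1)\beta$ for some $\beta\ge0$ in $A$. For $a,b\ge0$, this means that $b$ arises from $a$ by successive subdivisions $\lambda\mapsto\lambda P$. Indeed, the largest monomial of $\beta$ must occur in $a$; subdivide it and use induction.

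A *$P$-trace at $z\in\bar H$* is a nonzero additive map $\tau:A\to\mathbb R$, nonnegative on $\Lambda$, with $\tau(r_ia)=z(r_i)\tau(a)$ for all $i$ and $a$.

**Lemma 6.** *Suppose $\tau(a)>0$ for every $P$-trace $\tau$.*

*(i) Modulo $(1-P)A$, the element $a$ is congruent to a nonnegative element. For each $b\in A$, the ratio $\tau(b)/\tau(a)$ is bounded over all $P$-traces.*

*(ii) If also $a/(1-P)\ge0$, then $a\to a'$ for some $a'\ge0$.*

*Proof.* Order $A/(1-P)A$ by the images of the nonnegative elements. The sum of finitely many monomial generators of $A$ over $\mathbb Z\langle r\rangle$ is an order unit.

An extreme state $\tau$ is the sum of the positive functionals $\tau(r_i\,\cdot)$. Each is therefore a multiple of $\tau$, so $\tau$ is a $P$-trace. Hence all states are positive at $a$. By the standard criterion [G, Ch. 4], some multiple $ma$ is an order unit. This gives the bound on ratios.

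Let $T_\delta$ be the linear operator that subdivides monomials until all are at most $\delta$. Explicitly, $T_\delta a=a+(P-1)\beta$, where $\beta$ is the part of $a/(1-P)$ on monomials greater than $\delta$. This operator is positive, and it kills any given element of $(1-P)A$ once $\delta$ is small. Hence $mT_\delta a\ge0$ for small $\delta$. This proves the rest of (i), and (ii). ∎

For $\Lambda=\langle r\rangle$, the $P$-traces are the positive multiples of evaluations at points of $\bar H$.

### 4.2 (a) implies (b)

Let $\phi:K_r\to K_t$ be bi-Lipschitz, and let $\Gamma$ be the group generated by both lists. We use two known facts.

- $C_r=C_t$ [FM, Theorem 3.3].
- There are a word $w_0$ and a finite set $\mathcal B$ of nonnegative elements of $\mathbb Z\Gamma$ such that each $\phi[w_0w]$ is a disjoint union of cylinders whose weights are the terms of $r^wb_w$, with $b_w\in\mathcal B$.

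The second combines results of Falconer–Marsh, Cooper–Pignataro, Xi–Ruan and Rao–Ruan–Wang; see [RRW2, Lemmas 2.1, 2.4, 2.5].

Let $\chi\in H_t$. For every $k$,
$$\mu_{\chi(t)}(\phi[w_0])=\sum_{|w|=k}\chi(r^w)\,b_w(\chi).$$
The right side is comparable to $P(\chi)^k$, so $P(\chi)=1$. By symmetry $H_r=H_t$.

Also $b_w(\chi)=\sum_i\chi(r_i)b_{wi}(\chi)$. Choose $w$ maximizing $b_w(\chi)$. All extensions of $w$ then give the same value, so $\phi$ multiplies measure by a constant on $[w_0w]$. Theorem 1 gives (b).

### 4.3 (b) implies (c)

Fix a generic $\chi$, and put $\Lambda_0=\{\lambda\in\Gamma:\chi(\lambda)\in L_{\chi(r)}\}$. By (A0) and genericity, each element of $\Lambda_0$ agrees on $H$ with an integer polynomial in $r$, and with one in $t$.

If $\dim\Omega=1$, take $\Lambda=\Lambda_0\cap C$. Then (c2) holds and (c1) is trivial.

If $\dim\Omega\ge2$, we claim $\Lambda_0\subset C$. For $\lambda\notin C$, choose a facet form $\ell\ge0$ on $C$ with $\ell(\lambda)<0$. The facet contains a ratio. So for $T\ge0$ the character $(e^{-T\ell})_s$ lies in $H$ for some $s$ in a fixed bounded interval. Hence $\lambda$ is unbounded on $H$, and is not a polynomial in $r$. Take $\Lambda=\Lambda_0$. Then (c2) holds, and (A1) gives (c1).

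By (2), in both cases $\Lambda=C\cap\bigcap_\rho G_\rho\langle r\rangle$. Each $G_\rho$ is one of the finitely many cyclic subgroups of $\Gamma$ containing a given ratio on $\rho$. So, once we know that (c) implies (b), only finitely many monoids need testing.

The equality $H_r=H_t$, and the factor of $1-P$ in $\mathbb Z\Gamma$ vanishing on $H$, can be determined by Tarski's algorithm. Condition (c1) is integer programming, and (c2) is subring membership, decided by Gröbner bases over $\mathbb Z$. Thus (c) is decidable.

### 4.4 (c) implies (b)

**Lemma 7.** *Assume (c), and let $\chi$ be generic. Then $\chi(\Lambda)$ satisfies Theorem 1(c) for $\chi(r)$ and $\chi(t)$. Its dice correspond exactly to the nonnegative elements of $\mathbb Z\Lambda$ that equal $1$ on $H$.*

*Proof.* Identify $\Lambda$ with $\chi(\Lambda)$. Then $F(a)$ is the intersection of $\Lambda$ with the smallest face of $C$ containing $a$. So (c1) gives (A1).

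For a face $F\ne\{1\}$, define $z_F(\lambda)=\lambda^s$ on $F$ and $z_F=0$ elsewhere, with $s\ge0$ chosen so that $z_F\in\bar H$. Then $s=0$ exactly when $F$ contains just one $r_i$, and likewise exactly when it contains just one $t_j$. This gives the condition on $\nu$. Evaluating at the points $z_F$ also gives the statement about dice.

If $i$ is rigid and $\lambda\in F(r_i)$, write $\lambda=W(r)$ on $H$ with $W\in\mathbb Z[x]$. Evaluating at the corresponding $z_F$ gives $W(e_i)=1$. This is (A2).

It remains to prove (A0). Given $\lambda$, use (c1) to choose $u_\rho\in\Lambda\cap\rho$, $u_\rho\neq1$, with $\lambda u_\rho\in\langle r\rangle$. Each $r_i$ has a power that is a product of the $u_\rho$. So $\sum u_\rho E_\rho=1$ on $H$ for some $E_\rho\in A$.

The function $u=\sum u_\rho$ is positive on $\bar H$, and equals $1$ at every vertex of $\Delta$ lying in $\bar H$. By Tietze extension and integer approximation, some $W\in\mathbb Z\langle r\rangle$ is so close to $1/u$ that all the elements
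$$V_\rho=W+E_\rho(1-uW)$$
are positive on $\bar H$. By (c2) and Lemma 6(i), each $V_\rho$ agrees on $H$ with a nonnegative element of $\mathbb Z\langle r\rangle$. So does $\lambda=\sum(\lambda u_\rho)V_\rho$. The same argument applies to $t$. ∎

By Theorem 1, a homeomorphism carries $\mu_{\chi(r)}$ to $\mu_{\chi(t)}$. Measures of clopen sets are values of elements of $\mathbb Z\Omega$. By genericity, the same homeomorphism works at every point of $H$. This proves (b).

## 5. Constructing the bi-Lipschitz map

Assume that (b) holds and $r$ is tame. The construction of §2.2 may use ever more complicated dice. We will make it use only finitely many.

### 5.1 The use of tameness

A *cut* of $t$ is the list of weights of a partition of $K_t$ into at least two cylinders. Reading sequences in the corresponding blocks shows that passing to a cut preserves the bi-Lipschitz class.

**Lemma 8.** *There are $\varepsilon\in\mathbb Z\langle r\rangle$ and a cut of $t$, with formal sum $Q'$, such that $1-\varepsilon\in g\,\mathbb Z\Gamma_r$ and $4|\varepsilon|\le Q'$.*

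*Proof.* Let $B=\mathbb Z(C\cap\Gamma_r)$. Let $\mathfrak u$ be the kernel of the map $\mathbb Z[x]\to B/gB$ sending $x_i$ to $r_i$. It contains $1-\sum x_i$. The map is integral, so every homomorphism from $\mathbb Z[x]/\mathfrak u$ to an algebraically closed field extends to $B/gB$. By tameness, $\mathfrak u$ has no zero on $\Delta$.

Next, $\mathfrak u$ does not vanish at $e_i$ modulo any prime. Otherwise there is a homomorphism $z$ from $B$ to a field with $g(z)=0$ and $z(r_k)=\delta_{ik}$. Its support is an extreme ray $\rho$ containing only the ratio $r_i$. Write $r_i=y^a$, where $y$ generates $\rho\cap\Gamma_r$. The part $g_\rho$ of $g$ on $\rho$ divides $1-y^a$. A complex root of $g_\rho$ would contradict tameness. So $g_\rho=1$ and $g(z)=1$, a contradiction.

Choose $u_i\in\mathfrak u$ with $u_i(e_i)=1$. Let $u_0$ be the sum of the squares of generators of $\mathfrak u$. Then
$$u=\sum_ix_i^2u_i^2+u_0\sum_{i<j}x_ix_j\in\mathfrak u$$
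is positive on $\Delta$ and equals $1$ at the vertices. Given $\delta>0$, choose $W\in\mathbb Z[x]$ with $-\delta<1-uW<\delta$ on $\Delta$. By Pólya's theorem, a homogenization $\varepsilon_0$ of $1-uW$ of large degree $N$ satisfies $|\varepsilon_0|\le\delta(\sum x_i)^N$. Also $1-\varepsilon_0\in\mathfrak u$.

Choose $m$ with $r_i^m\in\langle t\rangle$ for all $i$. Take the product of the polynomials $1-\varepsilon_0(\zeta_1x_1,\dots,\zeta_nx_n)$ over all tuples of $m$th roots of unity. It is an integer polynomial in the $x_i^m$, divisible by $1-\varepsilon_0$. Write its image in $B$ as $1-\varepsilon_1\in gB$.

Then $E=|\varepsilon_1|$ is supported in $(\langle r\rangle\cap\langle t\rangle)\setminus\{1\}$. Its values on $\bar H$ are at most $(1+\delta)^{m^n}-1$, which is less than $1/2$ for small $\delta$.

Put $S=1/(1-Q)$. By Lemma 6(i), applied to $Q$ and $1-2E$, we have $2ES\le S$ outside a finite set of monomials. Let $c_k$ be least with $E^kS\le c_kS$. It is finite, because $\sigma S\le S$ for $\sigma\in\langle t\rangle$. For large $k$ the support of $E^{k+1}S$ misses the finite set, so $c_{k+1}\le c_k/2$.

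Thus $(1-4E^k)S\ge0$ for large $k$. Lemma 6(ii) gives $\beta\ge0$ with $Q'=1+(Q-1)\beta\ge4E^k$. Take $\varepsilon=\varepsilon_1^k$. (If $\varepsilon=0$, take $Q'=Q$.) ∎

Replace $t$ by this cut. By §4.2, (b) still holds. From now on $4|\varepsilon|\le Q$.

### 5.2 Returning to a finite set of dice

Choose $\Lambda$ as in (c), and regard dice as elements of $A=\mathbb Z\Lambda$, by Lemma 7. Grade $A$ by the classes of monomials modulo $\Gamma_r$. These classes form a finite group. Let $I$ be the ideal of elements all of whose homogeneous components vanish on $H$.

Each component of $\xi\in I$ is divisible by $f$ in $\mathbb Z\Omega$. So $(1-\varepsilon)\xi$ is divisible by $1-P$. Expanding $1/(1-P)$ shows that the quotient lies in $A$. We obtain an $A$-linear map $D:I\to A$ with
$$\xi=\varepsilon\xi+(1-P)D(\xi).\tag{6}$$

By Lemma 5(i), there is a homogeneous die $\theta_\kappa$ of each degree $\kappa$. Put $\theta=\sum\theta_\kappa$. Then $\theta+I$ consists of the elements all of whose components equal $1$ on $H$. Put
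$$\xi_0=(1-Q)\theta\in I,\qquad h=D(\xi_0).$$

**Lemma 9.** *Every $P$-trace is positive on $\theta+I$. Every $Q$-trace is positive at $h$.*

*Proof.* Let $\tau$ be a $P$-trace at $z$. Since $|\varepsilon(z)|\le1/4$, equation (6) gives $\tau(I)=0$. For $\lambda\in\Lambda$ of degree $\kappa$, choose $b\in\mathbb Z\langle r\rangle$ equal to $\lambda$ on $H$. Then $\lambda-b\theta_\kappa\in I$, so $\tau(\lambda)=b(z)\tau(\theta_\kappa)$. As $\tau\ne0$, some $\tau(\theta_\kappa)$ is positive. This proves the first claim.

Now let $\tau$ be a $Q$-trace at $z$, and let $F$ be the face on which $z>0$. Choose an extreme ray $\rho\subset F$ and a ratio $t_j\in\rho$. For $\lambda\in\Lambda\setminus F$, condition (c1) gives $t_j^N\lambda=\sigma\lambda'$ with $\lambda'\in\Lambda\cap\rho$ and $\sigma\in\langle t\rangle\setminus F$. Hence $\tau(\lambda)=0$.

For $r_i\in F$, define $T_i\tau=\tau(r_i\,\cdot)/z(r_i)$. A power of $r_i$ lies in $\langle t\rangle$, so the $T_i$ generate a finite abelian group acting on the $Q$-traces at $z$. We have
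$$(1-P)h=(1-\varepsilon)(1-Q)\theta.\tag{7}$$
So every $\tau'$ in the orbit of $\tau$ satisfies $\tau'(h)=\sum_{r_i\in F}z(r_i)(T_i\tau')(h)$. By the maximum principle, $\tau'(h)$ is constant on the orbit. The orbit average $\bar\tau$ therefore has $\bar\tau(h)=\tau(h)$, and it is both a $P$-trace and a $Q$-trace at $z$.

Apply the functional $\lambda\mapsto\lambda^s\bar\tau(\lambda)$ to (7), and differentiate at $s=0$:
$$\bar\tau(h)\sum_iz(r_i)\log\frac1{r_i}=(1-\varepsilon(z))\,\bar\tau(\theta)\sum_jz(t_j)\log\frac1{t_j}.$$
The right side is positive by the first claim. ∎

**Proposition 10.** *There is a finite set $\mathcal F$ of dice with the following property. For every homogeneous die $b$ there are $N\ge1$ and $d_v\in\mathcal F$ with*
$$b\to\sum_{|v|=N}t^vd_v .$$

*Proof.* **A base element.** Extend $\xi_0$ to generators $\xi_0,\dots,\xi_l$ of $I$ as a $\mathbb Z\langle t\rangle$-module. Put
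$$h'=(1+\varepsilon+\dots+\varepsilon^{k-1})h,\qquad \omega=|\varepsilon|^k\sum_j|D(\xi_j)|,\qquad \eta_j=\varepsilon^k\xi_j .$$
By Lemmas 9 and 6(i), there is a constant $K$, independent of $k$, such that every $Q$-trace satisfies
$$\tau(h')\ge\tfrac23\tau(h),\qquad\tau(\omega)\le4^{-k}K\tau(h).$$
Fix $k$ large. Lemma 6(i) gives $\gamma\in A$ with $h_0:=h'+(Q-1)\gamma\ge2\omega$. Put $d_0=\theta+(P-1)\gamma$. Since $(1-P)h'=\xi_0-\eta_0$, we get
$$(1-Q)d_0=(1-P)h_0+\eta_0.\tag{8}$$

**A contracting recursion.** For $c\in\mathbb Z^{l+1}$, put $d(c)=d_0+\sum c_j\eta_j\in\theta+I$. Let $c'_j=c_j+\delta_{j0}$. Because $4|\varepsilon|\le Q$, we can write $c_j'\varepsilon=\sum_ic_j^{(i)}t_i$ with integers $|c_j^{(i)}|\le\lceil|c_j'|/4\rceil$. By (6) and (8),
$$d(c)=\sum_it_i\,d(c^{(i)})+(1-P)\Big(h_0+\sum_jc_j'D(\eta_j)\Big).\tag{9}$$
If $\|c\|_\infty\ge2$, then $\|c^{(i)}\|_\infty<\|c\|_\infty$. If $\|c\|_\infty\le1$, then $\|c^{(i)}\|_\infty\le1$, and the last bracket in (9) is nonnegative because $h_0\ge2\omega$.

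Let $\|c\|_\infty\le1$. Iterating (9) shows that $d(c)/(1-P)\ge0$, since after $N$ steps the remaining sum involves only monomials at most $(\max t_j)^N$. By Lemmas 9 and 6(ii), $d(c)\to\tilde d(c)$ for some $\tilde d(c)\ge0$ in $\theta+I$. Let $\mathcal F$ be the set of homogeneous components of these finitely many elements $\tilde d(c)$. They are dice.

**Entering the recursion.** Given $b$ of degree $\kappa_0$, put $\hat b=b+\sum_{\kappa\ne\kappa_0}\theta_\kappa$. Modulo $(1-P)A$, equations (6) and (8) give
$$\hat b-Q^Md_0\equiv\varepsilon^k(\hat b-d_0)+(1+Q+\dots+Q^{M-1})\eta_0 .$$
For large $M$, the right side is an integer combination of elements $t^v\eta_j$ with $|v|\le M$. By (6), multiplying each by $\varepsilon^{M-|v|}$ does not change its class. Since $\varepsilon$ is a combination of the $t_i$, we obtain, for $N=M$,
$$\hat b=\sum_{|v|=N}t^vd(c_v)+(1-P)\beta_N .$$

Continue to larger $N$ using (9). Eventually all $\|c_v\|_\infty\le1$, and from then on $\beta_N$ is nondecreasing. It converges coefficientwise to $\hat b/(1-P)\ge0$. Its finitely many negative integer coefficients therefore disappear, and $\beta_N\ge0$ for large $N$.

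Thus $\hat b\to\sum t^v\tilde d(c_v)$. Take components of degree $\kappa_0$. ∎

### 5.3 (b) implies (a) for tame $r$

A *block of type $d$ and size $\sigma$* is a pair $(U,V)$. Here $V\subset K_t$ is a cylinder of weight $\sigma$, $d$ is a die, and $U\subset K_r$ is a disjoint union of cylinders whose weights are the terms of $\sigma d$. Such a die is necessarily homogeneous. Refine a block in three steps.

1. Apply Lemma 5(ii) in $V$. Each cylinder of $U$ is now matched with a union of cylinders of $K_t$.
2. Apply Lemma 5(ii) in each cylinder of $U$. This produces blocks $(U',V')$, each with $U'$ inside a single cylinder of $U$.
3. Apply Proposition 10 to each of these, splitting it into smaller blocks with types in $\mathcal F$.

Make all choices depend only on $d$. Start from $(K_r,K_t)$, which has type $1$, and iterate. Only finitely many refinement patterns occur. So there is $c>0$ such that a child of a block of size $\sigma$ has size between $c\sigma$ and $(\max t_j)\sigma$, and consists of cylinders of weight at least $c\sigma$.

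By step 2, both sets of a block have diameter at most the size of its parent, hence at most $\sigma/c$. The nested partitions therefore define a homeomorphism $\phi:K_r\to K_t$.

Given two distinct points, let $\sigma$ be the size of the last block containing both. They lie in different children, and so do their images. Hence both distances lie in $[c\sigma,\sigma/c]$, and $\phi$ is bi-Lipschitz. ∎

### 5.4 Proof of Corollary 4

The list $r$ is tame, and $H$ is the interior of $\Delta$. If (c) holds, each $t_j$ is a monomial in $r$ with nonnegative rational exponents that agrees with a polynomial on $\Delta$. The exponents are its orders of vanishing along the facets, so they are integers. The other two conditions follow from $H_r=H_t$ and (c2).

Conversely, assume the stated conditions. Evaluating $\sum m_j=1$ at $e_i$ shows that some $m_j$ is a power of $x_i$. So $C_t=C_r$, and $H_r\subset H_t$ forces $H_r=H_t$. Differentiating along the edge from $e_i$ to $e_k$ shows that some $m_j$ has the form $x_i^ax_k$. Thus (c) holds with $\Lambda=\langle r\rangle$. ∎

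## 6. Tameness cannot be dropped

Let $x,y\in(0,1)$ be multiplicatively independent. Define $r$ and $t$ by
$$P=3x^2+x^4+x^6+y(1+2x+x^4),$$
$$Q=3x^2+x^4+x^6+y(1+x+x^2+x^3+2x^4)+y^2(x+x^2).$$
Put $f=1-x-x^2-x^3-y(1+x)$ and $g=1+x-x^2+x^3$. Then
$$1-P=fg,\qquad 1-Q=f\,(g+xy).$$
Both cofactors are positive on the positive quadrant, so $H_r=H_t=\{f=0\}$. Both lists generate the monoid $\langle x^2,y,xy\rangle$. So (c) holds. We show that (a) fails.

Take $\chi$ and $\Lambda$ as in §4.3. Consider the homomorphism $\mathbb Z[x,y]/(f)\to\mathbb F_2[x]/(1+x^2)$ sending $y$ to $0$. It maps polynomials in the ratios into $\mathbb F_2$, and odd powers of $x$ to $x$. By (c2), $\Lambda$ contains no odd power of $x$. By (c1),
$$\Lambda\subset M:=x^{2\mathbb Z}\langle y,xy\rangle .$$

Suppose $\phi$ is bi-Lipschitz. As in §4.2, lengthen $w_0$ so that $b_w(\chi)$ is a constant $c$. Take $r_1=x^2$. One cylinder in the decomposition of $\phi[w_0]$ contains $\phi[w_01^k]$ for some $k$. Let $\gamma$ be its weight.

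This gives a $c\chi(x^{2k}/\gamma)$-map of $X_{\chi(r)}$ into $X_{\chi(t)}$. Any term $\lambda$ of any $b_w$ gives a $(\chi(\lambda)/c)$-map in the other direction. Composing them shows $\lambda x^{2k}/\gamma\in\Lambda$. So all the elements $a_w=b_w/\gamma$ lie in $\mathbb ZM$, and $a_\emptyset$ has a term equal to $1$.

Let $x_0>0$ solve $x_0+x_0^2+x_0^3=1$, and put $z=(x_0,0)$ and $z'=(-x_0,0)$. Elements of $\mathbb ZM$ take equal values at $z$ and $z'$. By genericity the $a_w$ agree on $\bar H$, so they have a common value $a\ge1$ at $z$.

Two partitions of a clopen set into cylinders have a common subdivision. Hence
$$a_\emptyset-\sum_{|w|=N}r^wa_w=(1-Q)\beta_N,\qquad\beta_N\in\mathbb ZM .$$
Let $\partial$ be either $\partial/\partial x$ at $z$ or $\partial/\partial y$ at $z'$. There are only finitely many distinct $a_w$, and $P(z)=Q(z)=1$. So the Leibniz rule gives
$$Na\,\partial P=\beta_N(z)\,\partial Q+O(1).$$
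For the first derivative $\partial P=\partial Q>0$, so $\beta_N(z)=Na+O(1)$. It follows that $\partial P=\partial Q$ for the second derivative too. But $P-Q=xyf$, whose $y$-derivative at $z'$ is $-x_0\,g(x_0)\ne0$.

So $K_r$ and $K_t$ are not bi-Lipschitz equivalent. This completes the proof of Theorem 3. ∎
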